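\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rmk}{Remark}[section]
\DeclareMathOperator{\dv}{div}
\newcommand{\V}{\mathcal V}\newcommand{\X}{\mathcal X}\newcommand{\N}{\mathcal N}
\newcommand{\Lay}{\mathcal L}\newcommand{\I}{\mathcal I}\newcommand{\D}{\mathcal D}
\newcommand{\Sm}{\mathcal S}\newcommand{\Col}{\mathcal C}\newcommand{\R}{\mathbb R}
\newcommand{\fa}{\mathfrak a}\newcommand{\fq}{\mathfrak q}\newcommand{\fs}{\mathfrak s}
\newcommand{\fo}{\mathfrak o}\newcommand{\fb}{\mathfrak b}\newcommand{\bS}{\mathbb S}
\newcommand{\bU}{\mathbf U}\newcommand{\be}{\mathbf e}\newcommand{\br}{\bar\rho}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title{Lagrangian approach to the global stability of viscous shallow water with a moving shoreline}
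\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the vacuum free boundary problem for the compressible Navier--Stokes equations with degenerate viscosity in an external potential. The main example is the two-dimensional viscous shallow water system in a basin with a moving shoreline. Global strong solutions to problems of this type were known in one dimension or under spherical symmetry. We prove that small perturbations of a state of rest give global solutions which return to rest at an algebraic rate. No symmetry and no compatibility condition is imposed on the data. We assume that there is drag, or that the potential is neither invariant under a rotation nor parabolic in some direction. For analytic potentials this condition is also necessary.
\end{abstract}

\section{Introduction}
\subsection{Formulation in Eulerian coordinates}
Consider a fluid which occupies a bounded domain $\Omega(t)\subset\R^n$, $n\ge2$, and is surrounded by vacuum:
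\begin{equation}\label{euler}
\begin{cases}
\rho_t+\dv(\rho u)=0,\quad \rho>0&\text{in }\Omega(t),\\
\rho(u_t+u\cdot\nabla u)+\nabla P(\rho)+\rho\nabla b+r\rho u=\dv(\rho^\theta S(\nabla u))&\text{in }\Omega(t),\\
\rho=0,\quad\rho^\theta S(\nabla u)\,\mathbf n=0&\text{on }\partial\Omega(t).
\end{cases}
\end{equation}
The boundary, with normal $\mathbf n$, moves with the fluid. The potential $b$ is smooth, $r\ge0$ is a drag coefficient, and
\[
P(\rho)=\tfrac{\gamma-1}{\gamma}\rho^\gamma,\qquad S(G)=\nu_1(G+G^T)+\nu_2(\operatorname{tr}G)\,\mathbb I,\qquad \nu_1>0,\quad 2\nu_1+n\nu_2>0 .
\]
Throughout the paper
\[
\gamma>1,\qquad 0<\theta\le\min\{1,\gamma-1\}.
\]
For $n=2$, $\gamma=2$, $\theta=1$, \eqref{euler} is the viscous shallow water (Saint-Venant) system \cite{GP,Ma}. Then $\rho$ is the depth, $b$ is the bottom and $\partial\Omega(t)$ is the shoreline. For $\gamma\le2$ the range also contains the isentropic gases whose viscosity is a power $\omega\in(0,1]$ of the temperature, since then $\theta=\omega(\gamma-1)$.

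Fix a level $c$ and put $H=c-b$. Let $\Omega$ be a bounded connected component of $\{H>0\}$, with $\nabla H\ne0$ on $\partial\Omega$. It need not be convex or simply connected. We set
\[
\alpha=\frac1{\gamma-1},\qquad a=\alpha\theta\in(0,\min\{1,\alpha\}],\qquad m=\alpha+1-a\ge1 .
\]
For shallow water $\alpha=a=m=1$. The state of rest is $u=0$, $\br=H^\alpha$ in $\Omega$. Our solutions stay close to $\overline\Omega$, so we may modify $b$ away from $\overline\Omega$ and assume that $H<0$ outside $\overline\Omega$ and $H=-1$ near infinity.

\subsection{Known results}
Global weak solutions for degenerate viscosities were obtained by Bresch and Desjardins \cite{BD} and by Vasseur and Yu \cite{VY}, among others. They give no control of the boundary of the wet region. For the free boundary problem without symmetry, Li, Wang and Xin \cite{LWX} proved local well-posedness of the two-dimensional viscous shallow water system. Gui, Wang and Wang \cite{GWW} proved local well-posedness in three dimensions for constant viscosity.

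The global results for strong solutions with degenerate viscosity that we know of all involve one space variable. Ou and Zeng \cite{OZ} treated a one-dimensional gas under gravity. Xin, Zhang and Zhu \cite{XZZ} treated the one-dimensional shallow water system with large data. Luo, Xin and Zeng proved the stability of Lane--Emden stars under radial perturbations, for constant \cite{LXZ1} and for degenerate \cite{LXZ2} viscosities. Recently Chen, Zhang and Zhu \cite{CZZ} constructed global classical solutions for large spherically symmetric data, with viscosities of shallow water type. Expanding spherically symmetric solutions are studied in \cite{Cao,HXY}.

For incompressible viscous surface waves without surface tension, Guo and Tice \cite{GT} obtained global solutions by a two-tier energy method, which couples low-order decay with high-order bounds. Gui \cite{Gui} carried this out in Lagrangian coordinates. His energy estimates use tangential derivatives, normal derivatives are recovered through good unknowns suggested by the stress condition, and the flow map is controlled by integrating the velocity gradient in time. No nonlinear compatibility condition is needed there.

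\subsection{Goal and ideas}
Our goal is to remove the symmetry assumption for \eqref{euler} near a state of rest, and to determine for which potentials that state attracts nearby solutions. We follow the scheme of \cite{Gui}. Three difficulties are new.

First, the velocity gradient cannot be expected to lie in $L^1_tL^\infty$. Near the vacuum the pressure relaxes at the rate $H^m$, and $\sup_H H^me^{-tH^m}\sim 1/t$. The slow part is confined to a layer of width $t^{-1/m}$, and it affects only the normal strain. We show that the other components are integrable in time. The normal strain obeys a damped ordinary differential equation along particle paths. This is related to the effective viscous flux of Hoff \cite{Ho} and to the pointwise arguments of \cite{LXZ1,LXZ2}.

Second, the displacement does not tend to zero, because every relabelling that preserves $\br$ is an equilibrium. We therefore write the force in terms of good unknowns which vanish on all these equilibria outside the layer. On each dyadic time interval the system becomes a small perturbation of its linearization. The norm with $K$ tangential derivatives then grows at most like $t^M$, \emph{with $M$ independent of $K$}. Interpolation with the decay of the physical energy gives the required integrability.

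Third, viscosity does not damp rigid motions. Without drag they lose energy only through their coupling to the potential. We express this by a nondegeneracy condition, in the spirit of the Shizuta--Kawashima condition.

\subsection{Plan of the paper}
Section \ref{s2} gives the Lagrangian formulation and the good unknowns. The theorems are stated in Section \ref{s3}. Section \ref{s4} contains the weighted inequalities and the linear damping estimate. Tangential derivatives are estimated in Section \ref{s5} and normal derivatives in Section \ref{s6}. The global theorem is proved in Section \ref{s7}. The appendices prove the local theorem and the non-decay theorem.

\subsection{Notations}
We write $L^p_a=L^p(\Omega,H^adx)$. Let
\[
\V=\{w: w,\nabla w\in L^2_a\},\qquad \X=\V+HL^2_a,\qquad
\|\sigma\|_*=\|\sigma\|_{\V^*}+\|H^{1-a}\sigma\|_{L^2_a}.
\]
Duality is taken with respect to $dx$, so $\|\cdot\|_*$ is equivalent to the dual norm of $\X$. Functions smooth on $\overline\Omega$ are dense in $\V$ \cite{Ku}. We fix a smooth nondecreasing $\chi$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. The constant $C_0$ depends only on the coefficients of \eqref{euler} and on $\Omega$, and may change from line to line.

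\section{Formulation in Lagrangian coordinates}\label{s2}
\subsection{Derivation of the system}
We use $\Omega$ as the reference domain. Let $\eta=x+\xi$ be the flow map, and set
\[
v=\eta_t,\qquad F=\nabla\eta,\qquad J=\det F,\qquad A=JF^{-T},\qquad \bS=J^{-\theta}S(\nabla vF^{-1}).
\]
The density is $\br/J$, and the pressure is $P=\bar PJ^{-\gamma}$ with $\bar P=H^{\alpha+1}/(\alpha+1)$. The system \eqref{euler} becomes
\begin{equation}\label{lag}
\int\br(v_t+rv)\cdot w+\int(H^a\bS-P\,\mathbb I)A:\nabla w-\int\br\,\nabla H(\eta)\cdot w=0\qquad(w\in\V),
\end{equation}
with $(\xi,v)|_{t=0}=(\xi_0,v_0)$. Extend $\rho$ and $\br$ by zero, and let $e(\rho)=\rho^\gamma/\gamma$. The energy
\[
E=\frac12\int_\Omega\br|v|^2+\int_{\R^n}\big(e(\rho)-e(\br)-H(\rho-\br)\big)\ \ge0
\]
satisfies
\begin{equation}\label{energy}
E'=-D,\qquad D=\int H^a\bS A:\nabla v+r\int\br|v|^2\ge0.
\end{equation}

\subsection{Tangential vector fields}
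Take $H_0>0$ so small that $\nabla H\ne0$ where $|H|\le5H_0$. Let $\be$ be a smooth field equal to $\nabla H/|\nabla H|^2$ where $|H|\le4H_0$, and put $\partial_H=\be\cdot\nabla$. The flow of $\be$ identifies the collar $\Col=\{0<H<3H_0\}$ with $(0,3H_0)\times\partial\Omega$.

Choose fields $Z_1,\dots,Z_L$ spanning the tangent bundle of $\partial\Omega$. Transport them to $\Col$ by this flow, and extend them smoothly to $\overline\Omega$. In $\Col$ they annihilate $H$ and commute with $\partial_H$. The letter $Z$ denotes any of the fields $Z_k$ or of the interior fields $\chi(H/H_0)\partial_i$. The notation $Z_k$ is reserved for the former.

In $\Col$ there are smooth functions $j>0$, $c_0$, $c_k$ such that
\[
j\dv V=\partial_H(jV\cdot\nabla H)+\D V,\qquad \D V=\sum_kZ_k(c_k\cdot V)+c_0\cdot V.
\]
Put $\I_kf=H^{-k}\int_0^Hs^kf\,ds$, the integral being taken along the flow of $\be$. If $\dv(H^aV)=H^af$ holds against test functions that need not vanish on $\partial\Omega$, then
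\begin{equation}\label{flux}
jV\cdot\nabla H=\I_a(jf-\D V)\quad\text{in }\Col .
\end{equation}
The vector $N=A\nabla H$ is a function of $x$ and the $Z_k\eta$ only. In $\Col$ we have $N\cdot Z_k\eta=0$ and $N\cdot\partial_H\eta=J$.

\subsection{Good unknowns}
Fix $\lambda\in(0,\frac14)$ and a time $T\ge4$ with $4T^{-1/m}\le H_0$. We work on $I=[T/4,T]$, with the time-independent width
\[
\delta=\lambda T^{-1/m}.
\]
We call $\Lay=\{H<4\delta\}$ the \emph{layer} and its complement the \emph{bulk}. Let
\[
\varpi=H+\delta(1-\chi(H/\delta))\sim H+\delta,\qquad P_*(s)=\chi(s/\delta)\frac{s^{\alpha+1}}{\alpha+1},\qquad\rho_*=P_*'.
\]
The good unknowns are
\[
\psi=HJ^{1-\gamma}-H(\eta),\qquad \pi=P-P_*(H(\eta)),\qquad\sigma=\br-J\rho_*(H(\eta)).
\]
For shallow water, $\psi$ is the elevation of the water surface. The normalized variables are
\[
q=\psi/\varpi,\qquad p=T\varpi^mq,\qquad U=(\xi,\nabla\xi,q),\qquad z=(Tv,T\nabla v,p),\qquad\bU=(U,z).
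\]

Suppose that $U$ is small. Then $H(\eta)=HJ^{1-\gamma}-\varpi q$ differs from $H$ by a small multiple of $\varpi$. Hence $P_*(H(\eta))=0$ where $H\le\delta/2$, and the cut-off is inactive in the bulk. By Piola's identity $\dv(P_*(H(\eta))A)=J\rho_*(H(\eta))\nabla H(\eta)$, so
\begin{equation}\label{force}
\int PA:\nabla w+\int\br\,\nabla H(\eta)\cdot w=\int\pi A:\nabla w+\int\sigma\nabla H(\eta)\cdot w .
\end{equation}
Let $\bar\pi,\bar\sigma$ be the values of $\pi,\sigma$ at $\xi=0$. They are supported in $\Lay$. Put $\pi'=\pi-\bar\pi$ and $\sigma'=\sigma-\bar\sigma$. The set $\{H\ge\delta\}$ is connected and does not meet $\eta(\partial\Omega)$, so it lies in $\eta(\Omega)$. A change of variables then gives $\int\sigma'=0$.

A \emph{symbol} is a function of $(x,\bU)$, smooth in $\bU$ near $0$, all of whose derivatives with respect to $\bU$ and the fields $Z$ are bounded independently of $T$ and $\lambda$. For example, $1_\Lay$ is a symbol. In identities, $O(1)$ denotes a symbol and $O(U)$ a symbol vanishing at $U=0$.

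With $h=HJ^{1-\gamma}$, in the bulk we have
\[
\sigma=J\big(h^\alpha-(h-\psi)^\alpha\big),\qquad\pi=\frac{h^{\alpha+1}-(h-\psi)^{\alpha+1}}{\alpha+1}.
\]
In the layer $P_*^{(k)}$ has size $\delta^{\alpha+1-k}$, and $T\delta^m=\lambda^m$. It follows that
\begin{align}
&\sigma'=H^a\varpi^{m-1}\fs(H,q,J),\qquad \fs=q(\alpha+O(U))+1_\Lay O(U),\qquad\fs=0\text{ for }H\le\delta/2,\label{sig}\\
&TH^{-a}\pi'=p(1+O(U))+\lambda^m1_\Lay O(U),\qquad TH^{-a}(\bar\pi,\varpi\bar\sigma)=\lambda^m1_\Lay O(1).\label{pi}
\end{align}

\subsection{Linearized form of the system}
Define
\[
\fa(v,w)=\int H^aS(\nabla v):\nabla w+r\int\br\,v\cdot w,\qquad
\fq(w)=(\gamma-1)H\dv w+\nabla H\cdot w=\frac{\dv(\br w)}{\alpha H^{\alpha-1}} .
\]
The operator $\fq$ maps $\V$ boundedly to $\X$. The letter $R$ denotes any \emph{remainder}, that is, a function of the form
\begin{equation}\label{rem}
R=O(U)z+1_\Lay\big(\lambda^mO(U)+O(1)Tv+\delta\,O(1)T\nabla v\big).
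\end{equation}

The function $\sigma$ is too singular for $\sigma(\nabla H(\eta)-\nabla H)$ to be a remainder. We remove this term by changing the test function. Let
\[
\mathbb M=\mathbb I-\be(\eta)\otimes(\nabla H(\eta)-\nabla H).
\]
Then $\nabla H(\eta)\cdot\mathbb Mw=\nabla H\cdot w$ in $\Col$, while $T\sigma=O(1)p$ outside $\Col$. Test \eqref{lag} with $\mathbb Mw$, use \eqref{force}--\eqref{pi}, and subtract the identity for $\xi=0$. Since $(\gamma-1)\alpha=1$, we get
\begin{equation}\label{L1}
\int\br v_t\cdot w+\fa(v,w)-\int\sigma'\fq(w)=\int\br(\mathbb I-\mathbb M^T)v_t\cdot w+\frac1T\int H^a(R:\nabla w+R\cdot w).
\end{equation}
Next,
\[
\sigma_t=-\dv\big(\rho_*(H(\eta))A^Tv\big)=-\rho_*(H(\eta))A:\nabla v-J\rho_*'(H(\eta))\nabla H(\eta)\cdot v .
\]
These two expressions give, with two different remainders,
\begin{equation}\label{L2}
T\big(\sigma'_t+\dv(\br v)\big)=\dv(H^aR)=H^{a-1}R .
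\end{equation}
Finally, the definition of $\psi$ gives
\begin{equation}\label{L3}
\psi+\fq(\xi)=H\,O(\nabla\xi)\nabla\xi+O(\xi)\xi,\qquad \psi_t+\fq(v)=H\,O(\nabla\xi)\nabla v+O(\xi)v,
\end{equation}
where $O(\xi)$ is a smooth function of $(x,\xi)$ vanishing at $\xi=0$.

\section{Main result}\label{s3}
\subsection{Function spaces}
Let $K\ge4n+12$ be even and $K_1=K/2+1$. For a family $\Gamma$ of vector fields, $\Gamma^\mu$ denotes a product of $|\mu|$ of them. The size of the data is
\[
\epsilon_0=\sum_{|\mu|\le K}\big(\|Z^\mu\xi_0\|_{W^{1,\infty}}+\|Z^\mu v_0\|_\V\big).
\]
With $\tilde\Gamma=(t\partial_t,Z)$ set
\[
\tn f_T=\sum_{|\mu|\le K}\|t^{-1/4}\tilde\Gamma^\mu f\|_{L^2(0,T;L^2_a)}+\sum_{|\mu|\le K_1}\|t^{1/4}\tilde\Gamma^\mu f\|_{L^2(0,T;L^\infty)} .
\]
A \emph{solution on $[0,T]$} is a function $v$ with $\tn{(v,\nabla v)}_T<\infty$ such that $\xi=\xi_0+\int_0^tv$ satisfies \eqref{lag}, $v(0)=v_0$, and $\|\xi(t)\|_{W^{1,\infty}}\le\varepsilon_*$. Here $\varepsilon_*=\varepsilon_*(K)$ is a small constant. In particular $\eta(t)$ is bi-Lipschitz, and we recover a solution of \eqref{euler} on $\Omega(t)=\eta(t,\Omega)$.

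\subsection{Main theorems}
\begin{thm}[Local well-posedness]\label{local}
Solutions are unique, and the following statements hold.

{\rm(i)} Given $T$, if $\epsilon_0$ is small enough there is a solution on $[0,T]$, and $\tn{(v,\nabla v)}_T\le C_T\epsilon_0$.

{\rm(ii)} A solution on $[0,T]$ with $\sup_t\|\xi\|_{W^{1,\infty}}<\varepsilon_*$ extends beyond $T$.

{\rm(iii)} Let $v$ be a solution on $[0,T']$ for all $T'<T$. Suppose that on $(T/2,T)\times\Omega$ the functions $v,\nabla v$ are bounded and $\tilde\Gamma^\mu(v,\nabla v)\in L^2_tL^2_a$ for $|\mu|\le K$. Then $v$ is a solution on $[0,T]$.
\end{thm}

A \emph{rigid field} is an affine vector field with antisymmetric differential. We call $b$ \emph{nondegenerate} if neither of the following holds.
\begin{itemize}
\item[(D1)] $W\cdot\nabla b=0$ in $\Omega$ for some rigid field $W\ne0$.
\item[(D2)] $\nabla(e\cdot\nabla b)=\omega^2e$ in $\Omega$ for some unit vector $e$ and some $\omega>0$.
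\end{itemize}
In the plane, (D1) says that the basin is invariant under rotation about a point. Condition (D2) says that, in suitable coordinates, it has locally the form $b=\frac12\omega^2y_1^2+f(y_2)$.

\begin{thm}[Non-decay theorem]\label{nondecay}
Let $r=0$, and suppose that the identity in {\rm(D1)} or {\rm(D2)} holds in a neighbourhood $\mathcal O$ of $\overline\Omega$. Then there are arbitrarily small smooth data for which no global solution with $\Omega(t)\subset\mathcal O$ satisfies $\|v(t)\|_{L^\infty}\to0$.
\end{thm}

\begin{thm}[Global well-posedness and decay]\label{main}
Assume that $r>0$ or that $b$ is nondegenerate. Let $\kappa=1/(16m)$. There exist $K$ and $\varsigma,C>0$ such that, if $\epsilon_0$ is small enough, \eqref{lag} has a unique global solution. For $t\ge1$ it satisfies
\begin{gather*}
\|\xi(t)\|_{W^{1,\infty}}+t\|\nabla v(t)\|_{L^\infty}+t^{1+\kappa}\|v(t)\|_{L^\infty}+t^{1/m}\|\psi(t)\|_{L^\infty}\le C\epsilon_0^\varsigma,\\
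E(t)\le Ct^{-(\alpha+2)/m}.
\end{gather*}
Consequently $\eta(t)$ converges uniformly as $t\to\infty$, and $\partial\Omega(t)$ lies within distance $Ct^{-1/m}$ of $\partial\Omega$. Moreover $\rho^{\gamma-1}$ is comparable to the distance to $\partial\Omega(t)$, uniformly in time.
\end{thm}

\begin{rmk}\rm
If $b$ is analytic near $\overline\Omega$, the two theorems show that the state of rest is asymptotically stable if and only if $r>0$ or $b$ is nondegenerate. For shallow water, the elevation of the surface, the displacement of the shoreline and $\nabla u$ are $O(t^{-1})$, and the energy is $O(t^{-3})$. We do not claim that these rates are optimal. Laminar friction, with $ru$ in place of $r\rho u$, is not covered.
\end{rmk}

\begin{rmk}\rm
The data include every $(\rho_0,u_0)$ with the mass of $\br$ such that $(\rho_0^{\gamma-1},u_0)$ extends to a smooth pair close to $(H,0)$. Indeed, a diffeomorphism close to the identity pulls $\rho_0\,dy$ back to $\br(1+f)dx$, with $f$ smooth and small and $\int\br f=0$. One solves $\dv(\br W)=\br f$ with $W$ smooth and zero on $\partial\Omega$, by integrating along $\partial_H$ near the boundary and correcting inside. Moser's deformation argument \cite{Mo} then produces $\xi_0$.
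\end{rmk}

\section{Preliminary estimates}\label{s4}
On $I\times\Omega$ we use the fields
\[
\Gamma=(\lambda T\partial_t,\ \lambda Z)
\]
and the measure $H^adx\,dt/T$. We write $\|f\|$ for the corresponding $L^2$ norm and $\|f\|_k^2=\sum_{|\mu|\le k}\|\Gamma^\mu f\|^2$.

The fields $Z$ are tangent to $\partial\Omega$, and $ZH/H$ is smooth. So integration by parts gives no boundary terms in $x$, and the Gagliardo--Nirenberg inequalities hold as for conormal derivatives \cite{Gue}; in time one extends by reflection. For $0\le i\le k$ and $2\le p_0\le\infty$,
\begin{equation}\label{GN}
\sum_{|\mu|\le i}\|\Gamma^\mu f\|_{L^{p_1}}\le C_{k,\lambda}\|f\|_{L^{p_0}}^{1-i/k}\|f\|_k^{i/k},\qquad\frac1{p_1}=\frac{1-i/k}{p_0}+\frac i{2k}.
\end{equation}
The same holds at fixed time for the fields $Z$ alone. H\"older's inequality yields Moser's estimate
\begin{equation}\label{Moser}
\|\Gamma^{\mu_1}f_1\cdots\Gamma^{\mu_l}f_l\|\le C_{k,\lambda}\sum_i\|f_i\|_k\prod_{i'\ne i}\|f_{i'}\|_{L^\infty}\qquad(|\mu_1|+\dots+|\mu_l|\le k).
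\end{equation}
For $p_1>2$ we have $\int_0^{3H_0}|f|\,ds\le C(\int_0^{3H_0}s^a|f|^{p_1}ds)^{1/p_1}$, because $a\le1$. Together with the Sobolev embedding on $\partial\Omega$ and on $\{H>2H_0\}$, this gives
\begin{equation}\label{emb}
\|f\|_{L^\infty(\Omega)}\le C\sum_{|\mu|\le n+1}\|Z^\mu(f,\nabla f)\|_{L^{p_1}_a}.
\end{equation}
We also use the Hardy--Poincar\'e inequality \cite{Ku}
\begin{equation}\label{HP}
\inf_{c\in\R}\int H^s|f-c|^2\le C\int H^{s+2}|\nabla f|^2\qquad(s>-1).
\end{equation}
It implies $\int H^{a-1}|w|^2\le C\|w\|_\V^2$, and hence $\|1_\Lay w\|_{L^2_a}\le C\delta^{1/2}\|w\|_\V$.

\begin{lem}\label{hardy}
Let $\iota=a/2$ and $\delta_1=T^{-1/m}$. For $f\in\X$,
\[
\|f/\varpi\|_{L^2_a}^2\le C_0\lambda^{\iota-1}\big(\|f\|_\X^2+\|1_{\{H>\delta_1\}}f/H\|_{L^2_a}^2\big).
\]
\end{lem}
\begin{proof}
The part of $f$ in $HL^2_a$ is harmless, so let $f\in\V$. We have $\varpi^{-2}\le C\delta^{\iota-1}H^{-1-\iota}$. The exponent $a-1-\iota$ exceeds both $-1$ and $a-2$. Hardy's inequality and scaling therefore give
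\[
\int_0^{\delta_1}s^{a-1-\iota}f^2ds\le C\delta_1^{1-\iota}\Big(\int_0^{2\delta_1}s^a|\partial_Hf|^2ds+\int_{\delta_1}^{2\delta_1}s^{a-2}f^2ds\Big).
\]
Integrate over $\partial\Omega$ and use $\delta=\lambda\delta_1$.
\end{proof}

The next lemma contains a weighted Korn inequality, for which see also \cite{ADL}.

\begin{lem}\label{static}
For $w\in\V$, and for $\sigma$ with $\|\sigma\|_*<\infty$,
\[
\inf_{W\text{ rigid}}\|w-W\|_\V^2\le C_0\,\fa(w,w),\qquad
\|\sigma\|_*\le C_0\Big(\sup_{\|w\|_\V\le1}\int\sigma\fq(w)+\Big|\int\sigma\Big|\Big).
\]
\end{lem}
\begin{proof}
Let $k\in\{a,\alpha\}$, and let $g\in L^2_a$ satisfy $\int H^kg=0$. We first find $Y$ with
\begin{equation}\label{bog}
\dv(H^kY)=H^kg,\qquad\|Y/H\|_{L^2_a}+\|\nabla Y\|_{L^2_a}\le C\|g\|_{L^2_a}.
\end{equation}
By \eqref{HP} with $s=2k-a$ and the Lax--Milgram theorem, there is $\phi$ such that $\int H^{2k-a+2}\nabla\phi\cdot\nabla f=-\int H^kgf$ for all $f$. The field $Y=H^{k-a+2}\nabla\phi$ solves the equation and obeys the bound on $Y/H$. The interior $H^2$ estimate for $\phi$ on Whitney balls gives the bound on $\nabla Y$. Note that $Y$ is a limit of compactly supported fields in the norm of \eqref{bog}.

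For the first inequality, let $g$ be an entry of the antisymmetric part of $\nabla w$, minus its mean for the weight $H^a$. Then $\nabla g$ is a combination of first derivatives of $\nabla w+\nabla w^T$. With $k=a$,
\[
\|g\|_{L^2_a}^2=-\int H^aY\cdot\nabla g\le C\|\nabla w+\nabla w^T\|_{L^2_a}\|g\|_{L^2_a}.
\]
Now apply \eqref{HP}.

For the second inequality it suffices, by duality, to solve $\fq(w)=f$ boundedly for $f\in\X$ with $\int H^{\alpha-1}f=0$. Write $f=f_1+Hf_2$ with $f_1\in\V$ and $f_2\in L^2_a$. Then $f-\fq(f_1\be)=Hg/\alpha$, where $g\in L^2_a$ and $\int H^\alpha g=0$. Take $w=f_1\be+Y$, with $Y$ from \eqref{bog} for $k=\alpha$.
\end{proof}

\begin{lem}[Linear damping]\label{damp}
Assume that $r>0$ or that $b$ is nondegenerate. Suppose that, on a time interval of length at least one,
\[
\int\br v_t\cdot w+\fa(v,w)-\int\sigma\fq(w)=\langle f,w\rangle\quad(w\in\V),\qquad\sigma_t+\dv(\br v)=g .
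\]
Then, with all norms taken in $L^2$ in time,
\[
\|v\|_\V+\|\sigma\|_*+\|\br v_t\|_{\V^*}\le C_0\Big(\|\fa(v,v)^{1/2}\|_{L^2_t}+\|f\|_{\V^*}+\|g\|_*+\Big\|\int\sigma\Big\|_{L^2_t}\Big).
\]
\end{lem}
\begin{proof}
By a covering argument we may take the interval $(0,1)$. Call the bracket on the right $\mathcal B$.

\emph{The velocity.} If $r>0$, Lemma \ref{static} gives $\|v\|_\V\le C\mathcal B$. Let $r=0$. Write $v=W+v^\perp$, where $W(t)$ is the $\V$-orthogonal projection onto rigid fields. Then $\|v^\perp\|_\V\le C\mathcal B$. For $w\in C_c^\infty(\Omega)$ the two equations give
\[
\frac{d^2}{dt^2}\int\br v\cdot w-\int\br v\cdot\nabla\fq(w)=\frac d{dt}\big(\langle f,w\rangle-\fa(v,w)\big)+\int g\,\fq(w).
\]
The operator $\nabla\fq$ is symmetric and nonpositive for the weight $\br$. The fields $W''-\nabla\fq(W)$ lie in a fixed finite-dimensional space, which is separated by finitely many $w$. Hence
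\[
\|W''-\nabla\fq(W)\|_{H^{-2}(0,1)}\le C\mathcal B .
\]
We also have $\|W\|_{L^2}\le C(\|W''\|_{H^{-2}}+\|W\|_{H^{-2}})$. By compactness, $\|W\|_{L^2}\le C\mathcal B$ will follow once we show that $W''=\nabla\fq(W)$ has no nonzero rigid solution.

The solutions form a finite-dimensional space invariant under $d/dt$. If it is nontrivial, it contains some $e^{\zeta t}W_0$ with $W_0$ complex and rigid, and
\[
\zeta^2\int\br|W_0|^2=-\alpha\int H^{\alpha-1}|\fq(W_0)|^2 .
\]
Thus $\zeta^2=-\omega^2\le0$, and we may take $W_0$ real. Note that $\fq(W_0)=-W_0\cdot\nabla b$. If $\omega=0$, then $\fq(W_0)=0$, which is (D1). If $\omega>0$, then $W_0$ is a gradient, hence constant, and (D2) holds. Both are excluded.

\emph{The other terms.} Let $G(t)\in\V^*$ be the functional $w\mapsto\int\sigma\fq(w)$. Since $\alpha\ge a$, we have $\|\dv(\br v)\|_*\le C\|v\|_\V$. So $\|G_t\|_{\V^*}\le C\mathcal B$. Integrating the first equation against a bump function in time shows that an average of $G$ is bounded by $C\mathcal B$. Hence $\|G\|_{\V^*}\le C\mathcal B$. Lemma \ref{static} bounds $\sigma$, and the first equation then bounds $\br v_t$.
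\end{proof}

\section{Energy estimates of the tangential derivatives}\label{s5}
In this section and the next, $v$ is a solution on $[0,T^*]$, and $T^*\ge4T_0$. We assume that
\begin{equation}\label{boot}
\|\bU\|_{L^\infty(I\times\Omega)}+\|\Gamma\bU\|_{L^\infty(I\times\Omega)}\le\varepsilon\qquad\text{for all }T\in[T_0,T^*].
\end{equation}
The parameters are chosen in the order $K$, $\lambda$, $T_0$, $\varepsilon$, $\epsilon_0$. In this section $\lesssim$ allows dependence on $K$, but not on the later parameters. We write $\fo$ for any quantity of the form
\[
C_K\lambda^\iota+C_{K,\lambda}(\varepsilon+T_0^{-1}),
\]
which is as small as we wish.

Put $\xi_\mu=\Gamma^\mu\xi$, $v_\mu=\Gamma^\mu v$, $\psi_\mu=\Gamma^\mu\psi$, $\sigma_\mu=\Gamma^\mu\sigma'$, and so on. Unless a time is specified, the norms of $\V$, $\V^*$, $\X$ and $\|\cdot\|_*$ now include the $L^2(I,dt/T)$ norm. Define
\[
X=\|(\xi,\nabla\xi,Tv,T\nabla v)\|_K,\qquad\N=X+\sum_{|\mu|\le K}\big(\|T\sigma_\mu\|_*+\|T\br\,\partial_tv_\mu\|_{\V^*}\big).
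\]
These are finite by the definition of a solution and by \eqref{lag}.

\subsection{Estimates of the remainders}
\begin{lem}\label{remlem}
We have $\|p\|_K\lesssim\N$, $\|q\|_K\lesssim\lambda^{(\iota-1)/2}\N$, $\|R\|_K\le\fo\N$ and $\N\lesssim X$. For $|\mu|\le K$,
\begin{equation}\label{psi}
\|\psi_\mu+\fq(\xi_\mu)\|_\X+T\|\partial_t\psi_\mu+\fq(v_\mu)\|_\X\le\fo X .
\end{equation}
Moreover $(v_\mu,\sigma_\mu)$ solves the system of Lemma \ref{damp} with sources $f_\mu,g_\mu$, and
\begin{gather}
\|Tf_\mu\|_{\V^*}+\|Tg_\mu\|_*+\Big\|T\int\sigma_\mu\Big\|_{L^2(dt/T)}\le\fo\N,\label{src}\\
\|T\sigma_\mu\|_*\le C_0\|Tv_\mu\|_\V+\fo\N .\label{infsup}
\end{gather}
\end{lem}
\begin{proof}
Let $\mathfrak F$ be a symbol vanishing at $\bU=0$. In $\Gamma^\mu\mathfrak F$, a field that falls on the variable $x$ brings a factor $\lambda$. The part that is at least quadratic in $\bU$ is estimated by \eqref{Moser} and \eqref{boot}. Hence
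\[
\|\Gamma^\mu\mathfrak F-\mathfrak F_\bU(x,0)\Gamma^\mu\bU\|\le(C_K\lambda+C_{K,\lambda}\varepsilon)\|\bU\|_K .
\]
Commutators of $\Gamma$ with $\nabla$ also bring a factor $\lambda$. This argument applied to \eqref{L3} gives \eqref{psi}; only $\xi$ and $v$ occur there. Applied to \eqref{rem}, with $m\ge1$ and $\delta\le\lambda$, it gives
\[
\|R\|_K\le(C_K\lambda+C_{K,\lambda}\varepsilon)\|\bU\|_K+C_K\lambda^{1/2}X .
\]
By \eqref{sig}, $TH^{-a}\varpi\sigma'=\alpha p+R$, and $\varpi\sim H$ on the support of $\sigma'$. So $\|p\|_K\lesssim\N+\|R\|_K$.

Where $H\le H_0$ we have $q_\mu=\psi_\mu/\varpi$. Where $H>\delta_1$ we have $q=p/(TH^m)$ and $TH^m\ge1$. So Lemma \ref{hardy} and \eqref{psi} give $\|q\|_K\lesssim\lambda^{(\iota-1)/2}(X+\|p\|_K)$. Since $\lambda\cdot\lambda^{(\iota-1)/2}\le\lambda^\iota$, these three bounds close, and they prove the first three assertions.

To differentiate \eqref{L1} along $Z$, replace $w$ by $-Zw-\br^{-1}\dv(\br Z)w$. The inertial term then commutes exactly with $Z$. The commutators with $\fa$ and $\fq$ contribute at most $C_K\lambda\N$ to $\|Tf_\mu\|_{\V^*}$, because $ZH/H$ is smooth. The remainders contribute $\fo\N$.

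It remains to consider $\br\,\Gamma^\mu((\mathbb I-\mathbb M^T)Tv_t)$. If all derivatives fall on $v_t$, its $\V^*$ norm is at most $C\varepsilon\N$, since $\|\mathbb I-\mathbb M\|_{W^{1,\infty}}\le C\varepsilon$. Otherwise we apply \eqref{Moser}, with $k=K-1$, to $\Gamma\mathbb M$ and $\Gamma(Tv)$.

The bound for $g_\mu$ follows from the two forms of \eqref{L2}. The commutators with $\dv(\br\,\cdot)$ consist of terms $\lambda H^\alpha O(1)\nabla v_{\mu'}$ and $\lambda H^{\alpha-1}O(1)v_{\mu'}$, which are controlled by \eqref{HP}. If $\mu$ contains only time derivatives, $\int\sigma_\mu=0$. Otherwise we integrate one $\lambda Z$ by parts and gain a factor $\lambda$. This proves \eqref{src}. Lemma \ref{damp} now gives \eqref{infsup}, the same bound for $\br\,\partial_tv_\mu$, and so $\N\lesssim X$.
\end{proof}

\subsection{Growth of the high-order norm}
\begin{prop}\label{growth}
There is $M>0$, independent of $K$, such that $\|\bU\|_K\le C_{K,\lambda,T_0}\,\epsilon_0T^M$ for $T\in[T_0,T^*]$.
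\end{prop}
\begin{proof}
Fix $|\mu|\le K$. We call $[T/4,T/2]$ the old interval and $[T/2,T]$ the new interval.

\emph{Step 1. The pressure term is a time derivative up to small errors.} Let $Q=\psi_\mu/\varpi$, and define $f$ by
\[
\sigma_\mu=H^a\varpi^{m-1}(\fs_qQ+f).
\]
We claim that
\begin{equation}\label{fclaim}
\|T\varpi^mf\|\le\fo\N,\qquad (f,T\partial_tf)=f_1+f_2,\quad\|f_1\|\le\fo\N,\quad\|f_2\|\lesssim\N,\quad \operatorname{supp}f_2\subset\overline\Lay .
\end{equation}
Both $TH^{-a}\varpi\sigma_\mu$ and $T\varpi^m\fs_qQ$ equal $\alpha p_\mu$ up to an error of norm $\fo\N$, by \eqref{sig} and Lemma \ref{remlem}. This gives the first bound.

For $\mu=0$ we have $f=\fs-\fs_qq$, and the decomposition is immediate from \eqref{sig}. For $\mu\ne0$, the chain rule shows that $f$ consists of three kinds of terms.
\begin{itemize}
\item The term $\fs_JJ_\mu$, where $\fs_J=O(U)+1_\Lay O(1)$. Here $J_\mu$ and $T\partial_tJ_\mu$ are controlled by $X$. The part in the layer goes into $f_2$.
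\item Products with at least two differentiated factors $\Gamma^{\mu'}(q,J)$. After $T\partial_t$ is applied, the total order is at most $K+1$. So \eqref{Moser}, applied to $\Gamma U$ with $k=K-1$, bounds them by $C_{K,\lambda}\varepsilon\N$.
\item Terms in which some $\lambda Z$ falls on a function of $H$. They carry a factor $\lambda$ and are supported in $\{H\ge H_0\}$. There $q$ is controlled by $p$, and $T\partial_tq_{\mu'}$ is controlled by $X$ through \eqref{psi}.
\end{itemize}
This proves \eqref{fclaim}.

Set
\[
\mathcal E_\mu(t)=\int H^a\varpi^m\big(\tfrac12\fs_qQ^2+fQ\big)dx=\frac12\int\sigma_\mu\psi_\mu+\frac12\int H^a\varpi^mfQ .
\]
Then
\[
\int\sigma_\mu\partial_t\psi_\mu=\frac{d}{dt}\mathcal E_\mu-\int H^a\varpi^m\big(\tfrac12\partial_t\fs_q\,Q^2+\partial_tf\,Q\big).
\]
By Lemma \ref{remlem}, $\|T\varpi^mQ\|\lesssim\N$ and $\|1_\Lay T\varpi^mQ\|\lesssim\lambda^m\|q\|_K\le\fo\N$. Also $|T\partial_t\fs_q|\le C_\lambda\varepsilon$. Together with \eqref{fclaim}, this gives
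\begin{equation}\label{pair}
\int_I\int H^a\,T\varpi^m|Q|\big(|f|+|T\partial_tf|+|T\partial_t\fs_q||Q|\big)\,dx\,\frac{dt}T\le\fo\N^2 .
\end{equation}

\emph{Step 2. A lower bound at the final time.} The Sobolev inequality in time, \eqref{fclaim} and \eqref{psi} give
\[
\sup_I\int H^aT\varpi^mf^2\lesssim\|T\varpi^mf\|\big(\|f\|+\|T\partial_tf\|\big)\le\fo\N^2,\qquad\sup_I\|\psi_\mu(t)\|_\X\lesssim\N .
\]
At $t=T$, let $e^2$ be the integral of $H^aT\varpi^mQ^2$ over the bulk, where $\fs_q\ge\alpha/2$. By Lemma \ref{hardy}, the integral of the same function over the layer is at most
\[
C\lambda^m\|Q(T)\|_{L^2_a}^2\lesssim\lambda^\iota(e^2+\N^2).
\]
Young's inequality now gives $T\mathcal E_\mu(T)\ge-\fo\N^2$.

\emph{Step 3. The energy estimate.} Let $\zeta(t)$ be nondecreasing, with $\zeta(T/4)=0$, $\zeta=1$ on the new interval, and $\zeta'\le C_0/T$. Test the equation for $v_\mu$ with $T\zeta v_\mu$. This is legitimate because $v_\mu\in L^2\V$ and $\br\,\partial_tv_\mu\in L^2\V^*$.

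By \eqref{psi} we may replace $-\int\sigma_\mu\fq(v_\mu)$ with $\int\sigma_\mu\partial_t\psi_\mu$, at the cost $\fo\N^2$. Using \eqref{src}, \eqref{pair} and Step 2, we get
\[
T\int_{T/2}^T\fa(v_\mu,v_\mu)\,dt\le T\int_I\zeta'\Big(\frac12\int\br|v_\mu|^2+\mathcal E_\mu\Big)dt+\fo\N^2 .
\]
The kinetic term is $\lesssim X^2/T$. For the other term use the second formula for $\mathcal E_\mu$, together with \eqref{pair}, \eqref{infsup} and \eqref{psi}. On the left apply Lemma \ref{damp} on the new interval. The result is
\begin{equation}\label{key}
\|Tv_\mu\|_{\V,\rm new}^2\le C_0\|Tv_\mu\|_\V\,\|\xi_\mu\|_{\V,\rm old}+\fo X^2 .
\end{equation}

\emph{Step 4. Iteration.} If $\mu$ contains a time derivative, then $\xi_\mu=\lambda Tv_{\mu'}$ with $|\mu'|=|\mu|-1$. So $\|\xi_\mu\|_\V\lesssim\lambda X$, and the right side of \eqref{key} is $\fo X^2$. If $\mu$ contains none, then \eqref{key} and $\partial_t\xi_\mu=v_\mu$ give
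\[
\|(\xi_\mu,Tv_\mu)\|_{\V,\rm new}^2\le C_0\|(\xi_\mu,Tv_\mu)\|^2_{\V,\rm old}+\fo X^2 .
\]
Let $\mathsf X(T)$ be the part of $X$ on the new interval. Passing from $T$ to $T/2$ changes the terms without time derivatives by an absolute factor, and the other terms by a factor at most $C2^K$. Summing over $\mu$, we obtain
\[
\mathsf X(T)^2\le C_0\mathsf X(T/2)^2+\fo\big(\mathsf X(T)^2+4^K\mathsf X(T/2)^2\big).
\]
Choose the parameters so that $4^K\fo\le\frac12$. Then $\mathsf X(T)\le2^M\mathsf X(T/2)$, where $M$ depends only on $C_0$. For $T\le4T_0$, Theorem \ref{local}(i) gives $X\le C\epsilon_0$. Iteration and Lemma \ref{remlem} finish the proof.
\end{proof}

\subsection{Decay of the low-order energy}
\begin{prop}\label{decay}
For $T\in[T_0,T^*]$,
\[
E(T)\le C_{K,\lambda,T_0}T^{-(\alpha+2)/m},\qquad\|z\|^2\le C_{K,\lambda,T_0}T^{-(a+1)/m}.
\]
\end{prop}
\begin{proof}
The layer has $H^adx$-measure at most $C\delta^{a+1}$. So \eqref{rem} and \eqref{boot} give, at each time,
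\[
\|R\|_{L^2_a}\le C\varepsilon\|z\|_{L^2_a}+C\delta^{(a+1)/2}.
\]
Also $|D-\fa(v,v)|\le C\varepsilon\|v\|_\V^2$. Apply Lemma \ref{damp} to \eqref{L1} and \eqref{L2}, and use $TH^{-a}\varpi\sigma'=\alpha p+R$. After absorbing the terms with a factor $\varepsilon$, we find, for $I'=I$ and for $I'=[T/2,T]$,
\begin{equation}\label{z}
\int_{I'}\|z\|_{L^2_a}^2\frac{dt}T\le CT\int_{I'}D\,dt+CT^{-(a+1)/m}.
\end{equation}

Let $\Lambda\ge1$. At a point $\eta(x)$ with $H(x)>\Lambda\delta_1$, the integrand of the potential energy is at most
\[
CH^{\alpha-1}\psi^2\le C\Lambda^{-m}T^{-1}H^ap^2 .
\]
Elsewhere the integrand is at most $C_\Lambda\delta_1^{\alpha+1}$, on a set of measure at most $C_\Lambda\delta_1$, because $|\psi|\le\varepsilon\varpi$. Hence, on $I$,
\[
E\le C(T^{-2}+\Lambda^{-m}T^{-1})\|z\|_{L^2_a}^2+C_\Lambda T^{-(\alpha+2)/m}.
\]
Average over $[T/2,T]$, and use \eqref{energy}, \eqref{z} and $\alpha+2=m+a+1$:
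\[
E(T)\le C(T^{-1}+\Lambda^{-m})E(T/2)+C_\Lambda T^{-(\alpha+2)/m}.
\]
The constant $C$ does not depend on $\Lambda$ or $T_0$. Choose $\Lambda$ and $T_0$ so that the first coefficient is at most $2^{-1-(\alpha+2)/m}$. Iteration gives the bound on $E$. Since $\int_ID\le E(T/4)$, \eqref{z} gives the bound on $z$.
\end{proof}

\section{Pointwise estimates of the normal derivatives}\label{s6}
From now on, constants may depend on $K,\lambda,T_0,\varepsilon$, but not on $\epsilon_0$, $T$ or $T^*$. Fix $K$ so large that
\[
\varsigma:=\frac{n+5}{K-1}\quad\text{satisfies}\quad\varsigma(M+1)\le\frac1{16m}.
\]
This is possible because $M$ does not depend on $K$.

\begin{prop}\label{point}
For $T\in[T_0,T^*]$ we have $|\bU|+|\Gamma\bU|\lesssim\epsilon_0^\varsigma$ and $|Tv|\lesssim\epsilon_0^\varsigma T^{-\kappa}$ on $I\times\Omega$.
\end{prop}

For $T\le4T_0$ this follows from Theorem \ref{local}(i). The rest of the section proves it for larger $T$. Throughout, $|\mu|\le1$ unless stated otherwise.

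\subsection{The integrable components}
Call a function \emph{negligible} if it is a symbol in $(\bU,\Gamma\bU)$, vanishes when $\bU=\Gamma\bU=0$, and is bounded by $C(|z|+1_\Lay+T^{-1})$. Examples are $z$, $Tv_t$, $TH^{-a}\pi'$, and their products with symbols. For negligible $f$, Propositions \ref{growth} and \ref{decay} give
\[
\|f\|_{L^\infty}\lesssim1,\qquad\|f\|\lesssim T^{-(a+1)/(2m)},\qquad\|f\|_{K-1}\lesssim\epsilon_0T^M .
\]
Apply \eqref{GN} with $p_1=4$, $i=n+5$ and $k=K-1$. Then $p_0\le8$, so $\|f\|_{L^{p_0}}\lesssim T^{-1/(8m)}$. By the choice of $K$,
\[
\|\Gamma^{\mu'}f\|_{L^4}\lesssim\mathfrak c:=\epsilon_0^\varsigma T^{-\kappa}\qquad(|\mu'|\le n+5).
\]
Let $\Sm$ be the class of functions that satisfy this bound for $|\mu'|\le n+3$. It contains the negligible functions and their first two $\Gamma$-derivatives.

For $f\in\Sm$ and $k\ge0$ we have
\begin{equation}\label{S}
\sup_{\{H\ge2H_0\}}|\Gamma^\mu f|+\int_0^{3H_0}\sup_{I\times\partial\Omega}|\Gamma^\mu f|\,ds+\sup_\Col|\Gamma^\mu\I_kf|\lesssim\mathfrak c .
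\end{equation}
The first two bounds follow from the Sobolev embeddings used for \eqref{emb}, now with the time variable included. The operator $\I_k$ commutes with $\partial_t$ and $Z_k$. For the interior fields write $\chi_0=\chi(H/H_0)$, and use
\[
\chi_0\partial_H\I_kf=\chi_0f-k\chi_0H^{-1}\I_kf,\qquad\chi_0f=\I_0(\chi_0\partial_Hf+f\partial_H\chi_0).
\]
If both $f$ and $\nabla f$ belong to $\Sm$, integration along $\partial_H$ shows that $|\Gamma^\mu f|\lesssim\mathfrak c$ everywhere. In particular
\begin{equation}\label{tan}
|\Gamma^\mu(Tv,TZ_kv)|\lesssim\mathfrak c .
\end{equation}
The bounds $\mathfrak c$ are summable over dyadic $T$. Integrating in time, we obtain the proposition on $\{H\ge2H_0\}$, and also $|Z^\mu(\xi,Z_k\xi)|\lesssim\epsilon_0^\varsigma$ everywhere. From now on we work in $\Col$.

The shear stress is integrable as well. Multiply the momentum equation, written with \eqref{force}, by $Z_k\eta$. This gives $\dv(H^aV)=H^af$ with
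\begin{align*}
V&=TA^T(\bS-H^{-a}\pi\mathbb I)Z_k\eta,\\
f&=T(\bS-H^{-a}\pi\mathbb I)A:\nabla Z_k\eta-TH^{-a}\sigma\,Z_k(H(\eta))+H^{m-1}T(v_t+rv)\cdot Z_k\eta .
\end{align*}
Here $Z_k(H(\eta))=HZ_k(J^{1-\gamma})-\varpi Z_kq$ contains a factor of size $\varpi$. By \eqref{sig} and \eqref{pi}, $V$ and $f$ become negligible once their values at equilibrium are subtracted. Since $N\cdot Z_k\eta=0$, we have $V\cdot\nabla H=TZ_k\eta\cdot\bS N$. So \eqref{flux} and \eqref{S} give
\begin{equation}\label{shear}
|\Gamma^\mu(TZ_k\eta\cdot\bS N)|\lesssim\mathfrak c .
\end{equation}

We have $\nabla vF^{-1}=J^{-1}\partial_Hv\otimes N+O(1)Z_kv$, with summation over $k$. Hence, with $\nu=2\nu_1+\nu_2>0$,
\begin{equation}\label{alg}
\begin{split}
Z_l\eta\cdot\bS N&=\nu_1J^{-\theta-1}|N|^2\,Z_l\eta\cdot\partial_Hv+O(1)Z_kv,\\
N\cdot\bS N&=\nu J^{-\theta-1}|N|^2J_t+O(1)Z_kv,\qquad J_t=N\cdot\partial_Hv+O(1)Z_kv .
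\end{split}
\end{equation}
Therefore $|\Gamma^\mu(TZ_k\eta\cdot\partial_Hv)|\lesssim\mathfrak c$. Only $J_t$ remains to be estimated.

\subsection{The normal strain}
Apply \eqref{flux} to \eqref{lag}. This gives $\bS N-H^{-a}PN=\mathbf E-H^m\mathbf B$, where
\begin{align*}
j\mathbf E&=\I_a\big(jH^{m-1}(v_t+rv)-\D(\bS A)\big),\\
j\mathbf B&=H^{-1}\I_\alpha\big(j\nabla H(\eta)\big)-\frac1{\alpha+1}\I_{\alpha+1}\D(J^{-\gamma}A).
\end{align*}
At equilibrium $\mathbf B=\nabla H/(\alpha+1)$. The operator $H^{-1}\I_\alpha$ is bounded on $L^\infty$, and $T\partial_t(J^{-\gamma}A)$ is negligible. So \eqref{S} and \eqref{tan} give
\[
|\Gamma^\mu(T\mathbf E,\ T\mathbf B_t,\ TN_t)|\lesssim\mathfrak c .
\]
Put $\fb=(\alpha+1)N\cdot\mathbf B/|N|^2$. Integration in time from $T_0$ gives $|Z^\mu(\fb-1)|\lesssim\epsilon_0^\varsigma$. None of these quantities depends on $\delta$, so we may now argue on the whole interval $[T_0,T^*]$.

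By \eqref{alg},
\begin{equation}\label{Jt}
\nu\,\partial_t\log J=\frac{J^\theta H^m}{\alpha+1}(J^{-\gamma}-\fb)+\mathsf e,\qquad
|\tilde\Gamma^\mu(\mathsf e,\fb_t)|\lesssim\epsilon_0^\varsigma t^{-1-\kappa}.
\end{equation}
The good unknown $y=J^{-\gamma}/\fb-1$ therefore solves
\[
y_t+kH^my=g,\qquad k=\frac{\gamma J^{\theta-\gamma}}{\nu(\alpha+1)},\qquad g=-(1+y)\Big(\frac\gamma\nu\mathsf e+\frac{\fb_t}\fb\Big).
\]
By \eqref{boot}, $k$ is bounded below by a positive constant, $|\tilde\Gamma(k,y)|\lesssim1$, and $|\tilde\Gamma^\mu g|\lesssim\epsilon_0^\varsigma t^{-1-\kappa}$.

Let $\mathsf w=(1+tH^m)^{-1-\kappa}$. Splitting Duhamel's integral at $t/2$ shows that
\[
|Y_t+kH^mY|\le B\,(H^m\mathsf w+t^{-1-\kappa})\quad\Longrightarrow\quad|Y|\lesssim(B+|Y(T_0)|)\,\mathsf w .
\]
We apply this first to $Y=y$. We then apply it to $Y=Zy$ and to $Y=ty_t$, whose equations have sources bounded by $C(H^m|y|+\epsilon_0^\varsigma t^{-1-\kappa})$. The result is $|\tilde\Gamma^\mu y|\lesssim\epsilon_0^\varsigma\mathsf w$.

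Since $J^{-\gamma}=\fb(1+y)$, we get $|Z^\mu(J-1)|\lesssim\epsilon_0^\varsigma$. From \eqref{tan}--\eqref{Jt} we also get
\begin{equation}\label{gradv}
|\tilde\Gamma^\mu\nabla v|\lesssim\epsilon_0^\varsigma\,t^{-1}(1+tH^m)^{-\kappa}.
\end{equation}

The vector $\partial_H\eta$ is a smooth function of $x$, the $Z_k\eta$, $J=N\cdot\partial_H\eta$, and the products $Z_k\eta\cdot\partial_H\eta$. The time derivative of such a product is $Z_kv\cdot\partial_H\eta+Z_k\eta\cdot\partial_Hv$. This expression and its $Z$-derivatives are $\lesssim\epsilon_0^\varsigma t^{-1-\kappa}$. Hence
\begin{equation}\label{gradxi}
|\Gamma^\mu(\xi,\nabla\xi)|\lesssim\epsilon_0^\varsigma .
\end{equation}

\subsection{The pressure}
In the bulk, multiply the momentum equation by $\be(\eta)$, and use $\be(\eta)\cdot\nabla H(\eta)=1$. This gives
\[
\dv(H^aV)=-T\sigma+H^af,\qquad V=TA^T(\bS-H^{-a}\pi\mathbb I)\be(\eta),
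\]
with $V$ and $f$ negligible. By \eqref{pi}, the flux $\Phi=jV\cdot\nabla H$ has the form
\[
\Phi=\Phi_1-j(1+O(U))p,\qquad\Phi_1=jT\be(\eta)\cdot\bS N .
\]
By \eqref{gradv}, $|\Gamma^\mu\Phi_1|\lesssim\epsilon_0^\varsigma(TH^m)^{-\kappa}$. By \eqref{sig}, $T\sigma=H^{a-1}p(\alpha+O(U))$. Therefore
\[
H\partial_H\Phi-(k_1-a)\Phi=-k_1\Phi_1+Hf_1,\qquad k_1=\alpha+O(U),\quad f_1\in\Sm .
\]
Away from the boundary this shows that $\partial_H\Phi\in\Sm$. So $|\Gamma^\mu\Phi|\lesssim\mathfrak c$ for $H\ge H_0$.

For $4\delta\le H\le H_0$ we integrate the equation starting from $H_0$. Since $\alpha\ge a$, we have $k_1-a\ge-C_0\varepsilon$. Take $\varepsilon$ so small that $C_0\varepsilon\le m\kappa/2$. Then
\[
|\Phi|\lesssim H^{-C_0\varepsilon}\mathfrak c+\epsilon_0^\varsigma\int_H^{H_0}\Big(\frac sH\Big)^{C_0\varepsilon}(Ts^m)^{-\kappa}\frac{ds}s\lesssim\epsilon_0^\varsigma(TH^m)^{-\kappa}.
\]
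In this region $\Gamma$ commutes with $H\partial_H$, and $|\Gamma k_1|\lesssim1$. So the same argument bounds $\Gamma\Phi$. Since $TH^m\ge\lambda^m$, we conclude that $|\Gamma^\mu(p,q)|\lesssim\epsilon_0^\varsigma$ in the bulk.

In the layer write $\psi=H(J^{1-\gamma}-1)-(H(\eta)-H)$. By \eqref{gradxi}, $\Gamma^\mu\psi$ differs from its value at $H=4\delta$ by at most $C\epsilon_0^\varsigma\delta$. Hence $|\Gamma^\mu(q,p)|\lesssim\epsilon_0^\varsigma$ in the layer too. This proves Proposition \ref{point}.\qed

\section{Proof of Theorem \ref{main}}\label{s7}
The exponent $M$ of Proposition \ref{growth} depends only on $C_0$. Fix $K$ as in Section \ref{s6}. Then fix $\lambda$, $T_0$ and $\varepsilon$ as required in Sections \ref{s5} and \ref{s6}, with $\varepsilon$ much smaller than $\varepsilon_*$.

If $\epsilon_0$ is small, Theorem \ref{local}(i) gives a solution on $[0,4T_0]$ which satisfies \eqref{boot} with $\varepsilon/2$ in place of $\varepsilon$. Let $T^*$ be the supremum of the times up to which the solution exists and \eqref{boot} holds.

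Suppose that $T^*<\infty$. By Proposition \ref{growth} and Theorem \ref{local}(iii), $v$ is a solution on $[0,T^*]$. By Theorem \ref{local}(ii), it extends beyond $T^*$. Proposition \ref{point} bounds the left side of \eqref{boot} by $C\epsilon_0^\varsigma$, with $C$ independent of $T^*$. This is at most $\varepsilon/2$ when $\epsilon_0$ is small. The left side of \eqref{boot} is continuous in $T$, because $\tilde\Gamma^\mu(v,\nabla v)$ is continuous in $t>0$ with values in $L^\infty$ for $|\mu|<K_1$. So \eqref{boot} holds beyond $T^*$, which is a contradiction.

Thus the solution is global. The decay estimates are Propositions \ref{decay} and \ref{point} with $t=T$. For $\psi$ we use
\[
|\psi|=T^{-1}\varpi^{1-m}|p|\le C T^{-1/m}|p| .
\]
Since $\|v\|_{L^\infty}$ is integrable in time, $\eta(t)$ converges uniformly. On $\partial\Omega$ we have $H(\eta)=-\psi$, which locates the free boundary. Finally, $\rho^{\gamma-1}\circ\eta=HJ^{1-\gamma}$ and $\eta(t)$ is uniformly bi-Lipschitz. This gives the last assertion.\qed

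\appendix
\section{Proof of Theorem \ref{local}}
Equation \eqref{lag} can be written as
\begin{equation}\label{lin}
\int\br v_t\cdot w+\fa(v,w)=\int H^a\mathbf G:\nabla w+\int\br\,\mathbf g\cdot w,
\end{equation}
where
\[
\mathbf G=O(\nabla\xi)\nabla v+H^mO(\nabla\xi),\qquad\mathbf g=\nabla H(\eta)-\nabla H .
\]
We first regard $\mathbf G$ and $\mathbf g$ as given.

\begin{lem}\label{linlem}
The solution of \eqref{lin} with $v(0)=v_0$ satisfies
\[
\tn{(v,\nabla v)}_T\le C_T\Big(\sum_{|\mu|\le K}\|Z^\mu v_0\|_\V+\tn{(\mathbf G,\mathbf g)}_T\Big).
\]
Suppose that $v_0=0$ and that the sources vanish for $t\le T_1$. Then the same estimate holds on $[T_1,T_1+\tau]$, $\tau\le1$, with $\partial_t$ in place of $t\partial_t$, without time weights, and with a constant depending only on $K$.
\end{lem}
\begin{proof}
Lions' theorem for $\V\subset L^2(\br\,dx)$ gives a unique solution, since $\fa(w,w)+\int\br|w|^2$ is coercive on $\V$. The function $\tilde v=v-v_0$ has zero initial value, and its sources are $\mathbf G-S(\nabla v_0)$ and $\mathbf g-rv_0$. Testing with $t^{-1/2}\tilde v$ bounds
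\[
\|t^{-1/4}\tilde v\|_{L^2\V}+\|t^{-3/4}\br^{1/2}\tilde v\|_{L^2L^2}.
\]
The functions $Z\tilde v$ and $t\partial_t\tilde v$ solve the same equation, with differentiated sources and additional terms of size $\|\tilde v\|_\V$ in $\V^*$. By induction the same bound holds for $\tilde\Gamma^\mu\tilde v$, $|\mu|\le K$. This is justified by difference quotients along the flow of $Z$ and along time dilations. In particular $t^{1/4}\br^{1/2}\tilde\Gamma^\mu v_t\in L^2L^2$ for $|\mu|<K$.

All norms below are taken in $L^2_t$ with the weight $t^{1/4}$. On $\{H\ge2H_0\}$ the pointwise bounds follow from Sobolev's inequality. In $\Col$, \eqref{flux} gives
\[
\Psi:=j(S(\nabla v)-\mathbf G)\nabla H=\I_a\big(jH^{m-1}(v_t+rv-\mathbf g)-\D(S(\nabla v)-\mathbf G)\big).
\]
Because $a\le1$ and $2a\le\alpha+1$, the Cauchy--Schwarz inequality gives
\[
|\I_af|^2\le C\int_0^Hs^af^2ds,\qquad|\I_a(H^{m-1}f)|^2\le C\int_0^Hs^\alpha f^2ds .
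\]
Treating the interior fields as in \eqref{S}, we find $\tilde\Gamma^\mu\Psi\in L^\infty(\Col)$ for $|\mu|\le K-n-3$. For the same $\mu$, integration along $\partial_H$ bounds $\tilde\Gamma^\mu Z_kv$ by a multiple of $1+|\log H|^{1/2}$.

By \eqref{GN} at fixed time, there is $p_1>2$ such that $Z^{\mu'}\tilde\Gamma^\mu\mathbf G\in L^{p_1}_a$ for $|\mu|\le K_1$ and $|\mu'|\le n+2$. Now $\partial_Hv$ is a linear combination of $\Psi$, $\mathbf G$ and the $Z_kv$, with smooth coefficients. So $Z^{\mu'}\tilde\Gamma^\mu\nabla v\in L^{p_1}_a$ as well. Then \eqref{emb} bounds $\tilde\Gamma^\mu(v,Z_kv)$ in $L^\infty$, and the formula for $\partial_Hv$ bounds $\tilde\Gamma^\mu\nabla v$.

The second statement is proved in the same way, since all time derivatives of $v$ vanish at $T_1$.
\end{proof}

\emph{Proof of} (i). We have $(t\partial_t)^i\int_0^tv=\int_0^t(1+s\partial_s)^iv\,ds$. So the $\tilde\Gamma$-derivatives of $(\xi-\xi_0,\nabla(\xi-\xi_0))$ are bounded by $Ct^{3/4}\tn{(v,\nabla v)}_t$ in $L^2_a$ up to order $K$. They are bounded by $Ct^{1/4}\tn{(v,\nabla v)}_t$ in $L^\infty$ up to order $K_1$. All the derivatives of $\xi_0$ that occur are in $L^\infty$.

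In a product of total order at most $K$, at most one factor has order above $K_1$. Hence $(\xi_0,v)\mapsto(\mathbf G,\mathbf g)$ is a smooth map near zero for the norms $\tn\cdot_T$. Its derivative in $v$ at zero involves only $\int_0^tv$, and satisfies the Volterra bound
\[
\tn{(\mathbf G,\mathbf g)}_t^2\le C_T\int_0^t\tn{(v,\nabla v)}_s^2\,ds .
\]
By Lemma \ref{linlem} and a Neumann series, the linearized problem is invertible. The implicit function theorem gives (i).

\emph{Proof of} (ii). Extend the sources of $v$ to $(0,T+1)$ by higher-order reflection in time. Let $v^e$ be the corresponding solution of \eqref{lin}. It equals $v$ for $t\le T$. We look for a solution $v^e+\tilde v$ on $[T,T+\tau]$, with $\tilde v=0$ for $t\le T$, in the norm of the second part of Lemma \ref{linlem}.

The difference between the nonlinear sources of $v^e$ and the extended sources vanishes for $t\le T$. Its norm on $[T,T+\tau]$ tends to zero with $\tau$.

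Differentiate $(\mathbf G,\mathbf g)$ in the direction $\tilde v$, and apply the vector fields. The term $O(\nabla\xi)\nabla\tilde v$ with all derivatives on $\tilde v$ is bounded by $C_K\varepsilon_*$ times the norm of $\tilde v$. Every other term contains either $\int_T^t\tilde v$, or a derivative of $\tilde v$ of less than the maximal order allowed in the norm in which it is estimated. Such a term gains a factor $\tau^{1/2}$ by Poincar\'e's inequality in time. For small $\varepsilon_*$ and $\tau$ we thus have a contraction on a small ball.

\emph{Proof of} (iii). Only the $L^\infty$ bounds near $t=T$ are missing. By \eqref{GN}, $\tilde\Gamma^\mu(v,\nabla v)\in L^{p_1}$ for some $p_1>2$ and all $|\mu|<K$. By \eqref{emb} and the Sobolev inequality in time, $\tilde\Gamma^\mu(v,Z_kv)$ is bounded for $|\mu|\le K_1$.

By \eqref{Moser} and \eqref{flux}, as in Lemma \ref{linlem}, the flux $\bS N-H^{-a}PN$ has bounded $\tilde\Gamma$-derivatives up to order $K_1$. In $\Col$, $\partial_t\nabla\xi=\nabla v$ is a smooth function of $\nabla\xi$, this flux and the $Z_kv$. Differentiate this ordinary differential equation. Induction on $|\mu|$ and Gronwall's lemma then bound $\tilde\Gamma^\mu\nabla v$ for $|\mu|\le K_1$.

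\emph{Uniqueness.} Suppose that two solutions $v,v'$ agree up to time $t_0$. The difference of their sources is bounded in $L^2_a$ by
\[
C\varepsilon_*\|v-v'\|_\V+C(1+\|\nabla v\|_{L^\infty})(t-t_0)^{1/2}\|v-v'\|_{L^2(t_0,t;\V)} .
\]
Since $t^{1/4}\nabla v\in L^2_tL^\infty$, the basic energy estimate for \eqref{lin} gives $v=v'$ on a longer interval.\qed

\section{Proof of Theorem \ref{nondecay}}
In case (D2), $\nabla b(x+se)=\nabla b(x)+\omega^2se$ for $x\in\Omega$ and small $s$. Hence $\eta=x+\epsilon\sin(\omega t)e$ solves \eqref{lag}, and its velocity does not decay. By uniqueness it is the only solution with its data. For paraboloids these are the planar oscillations found by Thacker \cite{Th}.

In case (D1), take $\xi_0=0$ and $v_0=\epsilon W$, and test \eqref{lag} with $W(\eta)$. The stress is symmetric, $\nabla W$ is antisymmetric, and $W\cdot\nabla b=0$ in $\mathcal O$. Therefore
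\[
\int\br\,v\cdot W(\eta)=\epsilon\int\br|W|^2\ne0
\]
for all $t$, and $v$ cannot tend to zero.\qed

\end{document}
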